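\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage{lmodern}
\usepackage[left=2.8cm,right=2.8cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\distr}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ff}{\mathsf{f}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\title[The topology of small sub-Riemannian balls]{Local maxima of the distance and the topology of small sub-Riemannian balls}
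\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small sub-Riemannian spheres need not be connected, and that small balls need not be contractible. This gives a negative answer to the problem on the topology of small balls in Montgomery's list of open problems.

Our structures are smooth, complete and equiregular of step $3$, and they agree with a Carnot group to infinite order at the center of the balls. The distance from the center has local maxima arbitrarily close to it, and the number of components of small spheres is unbounded. This behavior is generic among the flat perturbations of the group. The step is optimal: in step $2$, and in particular for fat structures, small balls are topological balls.
\end{abstract}

\maketitle

\section{Introduction and results}\label{s:intro}

\subsection{Sub-Riemannian geometry}
Let $M$ be a connected $n$-manifold, and let $\distr\subset TM$ be a smooth distribution of constant rank $k$, endowed with a smooth scalar product. Set $\distr^1=\distr$ and $\distr^{i+1}=\distr^i+[\distr,\distr^i]$. We always assume that $\distr^s=TM$ for some $s$, and we call the least such $s$ the \emph{step}. The structure is \emph{equiregular} if its \emph{growth vector} $(\dim\distr^1_q,\dots,\dim\distr^s_q)$ does not depend on $q$. Minimizing the length of curves tangent to $\distr$ defines a distance $\dd$, which induces the topology of $M$. We write
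\[
B(q,r)=\{\dd(q,\cdot)<r\},\qquad \bar B(q,r)=\{\dd(q,\cdot)\le r\},\qquad S(q,r)=\{\dd(q,\cdot)=r\}.
\]

Comparison geometry draws topological conclusions from the function $\dd(q,\cdot)$. It is well developed for \emph{fat} structures, those for which $\distr+[X,\distr]=TM$ wherever the section $X$ of $\distr$ does not vanish. In this class Rizzi and Silveira \cite{RS} used canonical Ricci curvatures to bound the maximum of $\dd(q,\cdot)$ from above, and deduced compactness and finiteness of the fundamental group. See also \cite{BGRV}.

This paper is about the opposite bound, which one expects to hold with no curvature assumption. Do the local maxima of $\dd(q,\cdot)$ stay away from $q$? More generally, is there a scale below which balls centered at $q$ have no topology? In the Riemannian case the injectivity radius is such a scale. When $k<n$, the exponential map is not a local diffeomorphism at the origin, and small spheres are singular.

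\subsection{Small balls}
In a Carnot group the dilations show that balls and spheres are homeomorphic to Euclidean ones. An equiregular structure, rescaled at $q$, converges to a Carnot group, and a small ball can be contracted inside a concentric ball of comparable radius \cite{Gromov}. It is then natural to expect that \emph{all sufficiently small balls centered at $q$ are homeomorphic to Euclidean balls}. Whether this is true is one of the open problems collected by Montgomery in \cite[Chapter 10]{Montgomery}. Our main result is that it fails, already at the level of homology.

\begin{theorem}[Topology of small balls]\label{t:main}
There is a complete, smooth, equiregular sub-Riemannian structure of step $3$ on $\R^n$, with $n=246$ and growth vector $(12,78,246)$, that has the following properties.
\begin{itemize}
\item[(i)] The function $\dd(0,\cdot)$ has a sequence of local maximum points converging to $0$.
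\item[(ii)] For every $m\geq1$ there is a non-empty open interval $I_m\subset(0,1/m)$ such that, for all $r\in I_m$, the sphere $S(0,r)$ has more than $m$ connected components, and
\[
\rank H_{n-1}(B(0,r);\Z)\geq m,\qquad \rank H_{n-1}(\bar B(0,r);\Z)\geq m .
\]
\end{itemize}
\end{theorem}

The growth vector is the maximal one for rank $12$ in dimension $246$, as for a generic germ of distribution. We have not tried to minimize these numbers.

\subsection{The model group}\label{s:model}
Let $U=\R^4$, $Y=\R^8$, and let $V_1=U\oplus Y$ be their orthogonal sum. Take the free nilpotent Lie algebra of step $3$ on $V_1$, and divide by the span of the brackets of length three that have an entry in $U$. The quotient is stratified:
\[
\mathfrak g=V_1\oplus V_2\oplus V_3,\qquad \dim V_1=12,\quad \dim V_2=66,\quad \dim V_3=\tfrac13(8^3-8)=168.
\]
Here $V_2=\Lambda^2V_1$, and $V_3$ is the third layer of the free Lie algebra on $Y$. Let $\G$ be the corresponding Carnot group, identified with $\R^{246}$ by exponential coordinates. We denote its dilations by $\delta_\rho$. We fix a left-invariant orthonormal frame $\hat X=(\hat X_1,\dots,\hat X_{12})$ whose first four elements span $U$.

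Let $\mathcal F$ be the set of frames $\hat X+V$ with growth vector $(12,78,246)$ at every point, where $V$ is smooth, is supported in the closed Euclidean unit ball, and vanishes to infinite order at $0$. Declaring such a frame orthonormal defines a complete structure. With the $C^\infty$ topology, $\mathcal F$ is a non-empty open subset of an affine Fr\'echet space, hence a Baire space.

\begin{theorem}[Genericity]\label{t:generic}
The frames that satisfy the conclusions of Theorem~\ref{t:main} form a residual subset of $\mathcal F$.
\end{theorem}

Since $\hat X\in\mathcal F$, the topology of small balls is not determined by the nilpotent approximation, and not even by the full Taylor series of the structure at the center.

\subsection{Sharpness of the step}
No example of this kind has step $2$. In particular there is none among contact, $3$-Sasakian or other fat structures. We claim no novelty for this fact (see Section~\ref{s:lit}), and include a short proof for completeness.

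\begin{proposition}[Step two]\label{p:step2}
Let $q$ be a point of a complete sub-Riemannian manifold of step at most $2$. For all small $r>0$, the pair $(\bar B(q,r),S(q,r))$ is homeomorphic to the pair formed by the closed unit ball of $\R^n$ and its boundary.
\end{proposition}

\subsection{Balanced points}\label{s:balanced}
Consider a complete structure on $\R^n$ with a global orthonormal frame $X=(X_1,\dots,X_k)$. Fix $q\in\R^n$ and $T>0$. A control $u\in L^2=L^2([0,T],\R^k)$ determines a curve $\gamma_u$ and its \emph{endpoint}:
\[
\dot\gamma_u=\sum_{j}u_jX_j(\gamma_u),\qquad\gamma_u(0)=q,\qquad \End(u):=\gamma_u(T).
\]
Minimizers from $q$ to points at distance $T$ are always parametrized by arc length.

\begin{definition}\label{d:balanced}
A finite set $\Pi\subset S(q,T)$ is \emph{balanced} if for each $p\in\Pi$ there are $N>n$ distinct minimizers $\gamma_{u_1},\dots,\gamma_{u_N}$ from $q$ to $p$, and covectors $\lambda_1,\dots,\lambda_N$ at $p$, such that:
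\begin{itemize}
\item[(a)] $\lambda_1+\dots+\lambda_N=0$;
\item[(b)] $u_\alpha$ is a critical point, with coercive Hessian, of the function on $L^2$
\begin{equation}\label{eq:Phi}
\Phi_\alpha(u)=\tfrac12\|u\|^2-\langle\lambda_\alpha,\End(u)-p\rangle+|\End(u)-p|^2;
\end{equation}
\item[(c)] $\gamma_{u_\alpha}(T/2)$ lies on no other minimizer from $q$ to a point of $\Pi$.
\end{itemize}
\end{definition}

By (b), $\lambda_\alpha$ is the final covector of a normal lift of $\gamma_{u_\alpha}$. Thus (a) is an analogue of the condition defining critical points of the distance in the sense of Grove and Shiohama \cite{GS}. There is one important difference. A singular minimizer can have many normal lifts, and these need not describe the behavior of the distance. Balanced points may therefore be invisible to $\dd(q,\cdot)$. A perturbation makes them visible.

\begin{theorem}[From balanced points to local maxima]\label{t:perturb}
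Let $\Pi\subset S(q,T)$ be balanced for the frame $X$. There is a sequence of frames $X^\nu$, converging to $X$ in $C^\infty$ and equal to $X$ outside a fixed compact subset of $B(q,T)\setminus\{q\}$, such that each point of $\Pi$ is a strict local maximum of the associated distance $\dd^\nu(q,\cdot)$, with value $T$.
\end{theorem}

\begin{theorem}[Existence of balanced points]\label{t:exist}
For every $m\geq1$ there is a sequence of frames on $\G$, converging to $\hat X$ in $C^\infty$ and equal to $\hat X$ outside a fixed compact subset of $\G\setminus\{0\}$, each of which has a balanced set of $m$ points in $S(0,2\pi)$.
\end{theorem}

The idea behind Theorem~\ref{t:exist} is the following. The $V_3$-component of the endpoint is a cubic function of the $Y$-component of the control. Along a curve that uses only $U$, a Lagrange multiplier in $V_3^*$ changes neither the first nor the second variation, however large it is. Hence a perturbation of size $\eta$ in the direction of $V_3$, paired with a multiplier of size $1/\eta$, acts on such a curve like an arbitrary magnetic field of unit size.

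We use these fields to balance triples of minimizers that meet at $120$ degrees. Each triple provides three minimizers and uses only two dimensions of $V_3$. With $84$ triples the minimizers outnumber the dimensions of $\G$, since $252>246$.

\subsection*{Open problem}
Our structures are perturbed at infinitely many scales, and they are not real-analytic. The method leaves the following question open.
\begin{center}
\emph{Are the small balls of a real-analytic sub-Riemannian structure contractible?}
\end{center}

\subsection{Comparison with recent literature}\label{s:lit}
The topology of small spheres was studied by Baryshnikov \cite{Baryshnikov}. The closest work is the recent one of Rizzi and Rovelli \cite{RR}, who treat the topology and regularity of small balls under an index condition. Theorem~\ref{t:main} shows that a positive result needs some hypothesis beyond smoothness and equiregularity. Our proof of Proposition~\ref{p:step2} is the usual dilation argument, combined with a Lipschitz estimate of Agrachev and Lee \cite{AL}.

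Two other problems of \cite[Chapter 10]{Montgomery} have recently received negative answers: the smoothness of minimizers \cite{nonsmooth}, and the Sard problem for the endpoint map \cite{LRT,WZ}. In comparison geometry, Rizzi and Zhang \cite{RZ} found a smooth step-two structure with no measure contraction property, in contrast with the analytic case \cite{BR}. We do not use these constructions.

Several of our tools have precedents. The minimizers of Section~\ref{s:free} are those of Brockett \cite{Brockett}. The one-forms of Lemma~\ref{l:calib} are a curved version of the calibrations used for Steiner networks, see Lawlor and Morgan \cite{LM}. Lemma~\ref{l:connect} is a connecting lemma for Hamiltonian trajectories in the spirit of \cite{FR}, and its last step is an elementary instance of the genericity arguments for singular curves in \cite{CJT}.

\subsection*{Structure of the paper}
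Section~\ref{s:end} collects standard facts on the endpoint map. Section~\ref{s:pert} proves Theorem~\ref{t:perturb}. In Section~\ref{s:proofs} we deduce Theorems~\ref{t:main} and~\ref{t:generic} from Theorems~\ref{t:perturb} and~\ref{t:exist}, and we prove Proposition~\ref{p:step2}. Sections~\ref{s:free} and~\ref{s:constr} contain the explicit construction that proves Theorem~\ref{t:exist}.

\section{Endpoint map and extremals}\label{s:end}

We keep the setting of Section~\ref{s:balanced}. Our reference for this section is \cite{ABB}.

\subsection{The endpoint map}
By Cauchy-Schwarz, $\dd(q,\End(u))^2\le T\|u\|^2$. The differential of the endpoint map is $d_u\End(v)=\xi(T)$, where
\begin{equation}\label{eq:lin}
\dot\xi=L(t)\xi+\sum_jv_jX_j(\gamma_u),\qquad \xi(0)=0,\qquad L(t):=\sum_ju_j(t)DX_j(\gamma_u(t)).
\end{equation}

\textbf{Notation.} We write $X^\nu\to X$ if the frames $X^\nu$ converge to $X$ in $C^\infty$ and coincide with $X$ outside a compact set independent of $\nu$. For large $\nu$ they define complete structures, whose objects carry the superscript $\nu$.

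We use the following facts \cite[Chapters 3 and 8]{ABB}.
\begin{itemize}
\item[(E1)] The map $\End:L^2\to\R^n$ is smooth, and the components of its second differential are compact bilinear forms.
\item[(E2)] If $X^\nu\to X$, then $\End^\nu\to\End$ with its first two derivatives, uniformly on bounded sets. If moreover $u^\nu\to u$ weakly, the $X^\nu$-trajectories of $u^\nu$ converge uniformly to $\gamma_u$.
\item[(E3)] If $X^\nu\to X$, then $\dd^\nu(q,\cdot)\to\dd(q,\cdot)$ locally uniformly.
\end{itemize}
By (E2), the controls of the minimizers from $q$ to a finite subset of $S(q,T)$ form a weakly compact set. They all have the same norm, so this set is compact in $L^2$.

\subsection{Normal and abnormal lifts}
If a curve of covectors solves $\dot\lambda=-\lambda L(t)$, then
\begin{equation}\label{eq:dual}
\langle\lambda(T),d_u\End(v)\rangle=\int_0^T\sum_jv_j\langle\lambda,X_j(\gamma_u)\rangle\,dt .
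\end{equation}
Such a solution is a \emph{normal lift} of $\gamma_u$ if $\langle\lambda,X_j\rangle=u_j$ for all $j$. By \eqref{eq:dual}, this means that $u$ is a critical point of $\frac12\|\cdot\|^2-\langle\lambda(T),\End\rangle$. Normal lifts, also called \emph{normal extremals}, are the trajectories of the Hamiltonian $H=\frac12\sum_j\langle\lambda,X_j\rangle^2$. Unit speed corresponds to $H=\frac12$.

A non-zero solution with $\langle\lambda,X_j\rangle=0$ for all $j$ is an \emph{abnormal lift}. It exists if and only if $d_u\End$ is not surjective, and then $\gamma_u$ is called \emph{singular}. All subarcs of a singular curve are singular. A non-singular minimizer has exactly one normal lift.

\begin{lemma}\label{l:interior}
Let $\gamma:[0,T]\to\R^n$ be a minimizer from $q$ with no singular subarc, and let $0<t<T$. Then $\dd(q,\cdot)$ is smooth near $\gamma(t)$, and no other minimizer of length $T$ from $q$ passes through $\gamma(t)$.
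\end{lemma}
\begin{proof}
Suppose that a minimizer agrees with $\gamma$ on an interval. Then it is non-singular, hence normal. Its lift agrees with that of $\gamma$ on this interval, so the two curves coincide. Apply this to any minimizer from $q$ to $\gamma(t)$ followed by $\gamma|_{[t,T]}$. We find that $\gamma|_{[0,t]}$ is the only minimizer from $q$ to $\gamma(t)$, and the second assertion follows.

A normal geodesic with no singular subarc does not minimize beyond a conjugate point \cite[Chapter 8]{ABB}, so $\gamma(t)$ is not conjugate. The distance is smooth near any point reached by a unique minimizer that is non-singular and non-conjugate \cite[Chapter 11]{ABB}.
\end{proof}

\section{Perturbation of balanced points}\label{s:pert}

\subsection{A connecting lemma}
A perturbation near the midpoint of a geodesic can change its final covector and make it non-singular, while keeping its endpoints and its length.

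\begin{lemma}\label{l:connect}
Let $(\gamma(t),\bar\lambda(t))$, $t\in[0,T]$, be a unit speed normal extremal with $\gamma$ injective, and let $O$ be a neighborhood of $\gamma(T/2)$. Let $\lambda^\nu\to\bar\lambda(T)$ be covectors at $\gamma(T)$ with $H(\lambda^\nu)=\frac12$. There are frames $X^\nu\to X$, equal to $X$ outside $O$, with the following property. For large $\nu$, the frame $X^\nu$ has a unit speed normal extremal on $[0,T]$ that starts over $\gamma(0)$, ends at $\lambda^\nu$, and has non-singular projection. These extremals converge to $(\gamma,\bar\lambda)$ in $C^\infty$.
\end{lemma}

\begin{proof}
Choose a hyperplane $W\subset\R^n$ transverse to $\dot\gamma(T/2)$, a compact interval $I\subset(0,T)$ centered at $T/2$, and $\delta>0$. If $I$ and $\delta$ are small, then $(t,w)\mapsto\gamma(t)+w$ embeds a neighborhood of $I\times\{|w|\le\delta\}$ in $O$, and the image of $I\times\{|w|\le\delta\}$ meets the curve only in $\gamma(I)$. The same holds for every curve $x(t)$ sufficiently $C^1$-close to $\gamma$. Fix $\chi\in C_c^\infty(\{|w|<\delta\})$ equal to $1$ near $0$. Our perturbations have the form
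\begin{equation}\label{eq:pert}
X'_j=X_j+u_j(t)\chi(w)V(t,w)\qquad\text{at the point }x(t)+w,
\end{equation}
where $|u(t)|=1$ and $V$ vanishes for $t$ near $\partial I$. Since $\sum_ju_j\dot u_j=0$, along $x(t)$ we have
\begin{equation}\label{eq:Lpert}
\sum_ju_jX_j'=\sum_ju_jX_j+V,\qquad \sum_ju_jDX'_j=\sum_ju_jDX_j+DV .
\end{equation}

\emph{Step 1: the final covector.} Using a fixed cut-off function, interpolate in the interior of $I$ from $(\gamma,\bar\lambda)$ to the extremal of $X$ that ends at $\lambda^\nu$. This gives a curve $(x(t),\lambda(t))$. We divide $\lambda$ by $\langle\lambda,\dot x\rangle$, which equals $1$ outside the interpolation region. Then $\langle\lambda,\dot x\rangle\equiv1$, and $(x,\lambda)\to(\gamma,\bar\lambda)$ in $C^\infty$ as $\nu\to\infty$. Set
\[
h_j=\langle\lambda,X_j(x)\rangle,\qquad u=\frac{h}{|h|},\qquad e=\dot x-\sum_ju_jX_j(x),\qquad \zeta=-\dot\lambda-\sum_ju_j\lambda DX_j(x).
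\]
The errors $e$ and $\zeta$ are supported in the interior of $I$, and tend to zero in $C^\infty$. Apply \eqref{eq:pert} with
\[
V(t,w)=e(t)+\langle\zeta(t),w\rangle\,\dot x(t).
\]
Then $\dot x=\sum_ju_jX_j'(x)$, and $\langle\lambda,X'_j\rangle=h_j+u_j(1-|h|)=u_j$. By \eqref{eq:Lpert}, the adjoint equation for $X'$ reads $\lambda DV=\zeta$. This identity holds on $W$, because $\langle\lambda,\dot x\rangle=1$. It also holds on $\dot x$, because
\[
\langle\lambda,\dot e\rangle=\langle\lambda,\ddot x\rangle-\sum_j\dot u_jh_j-\sum_ju_j\langle\lambda,DX_j\dot x\rangle=\langle\zeta,\dot x\rangle .
\]
Here we used $\langle\lambda,\ddot x\rangle=-\langle\dot\lambda,\dot x\rangle$ and $\sum_j\dot u_jh_j=0$. Hence $(x,\lambda)$ is a unit speed normal extremal of $X'$.

\emph{Step 2: non-singularity.} Call $X$ the frame obtained so far, and suppose that $x$ has an abnormal lift $\mu$. We show that an arbitrarily small perturbation \eqref{eq:pert} preserves the extremal $(x,\lambda)$ and increases the rank of $d_u\End$. At most $n$ repetitions then prove the lemma.

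A singular curve exists only if $k<n$, and then $k\geq2$. The smooth controls supported in the interior of $I$ and pointwise orthogonal to $u$ thus form an infinite-dimensional space. Choose such a control $v\ne0$ in $\ker d_u\End$, and let $\xi$ solve \eqref{eq:lin}. Suppose that $\xi=c(t)\dot x$ on $I$. Since $\ddot x=L\dot x+\sum_j\dot u_jX_j$, we get $v=\dot c\,u+c\,\dot u$. Orthogonality gives $\dot c=0$, and $c$ vanishes at the left end of $I$. So $v=0$, a contradiction.

Therefore $\xi$ and $\dot x$ are independent on some open interval $I'\subset I$. The covectors $\lambda$ and $\mu$ are also independent, as $\langle\mu,\dot x\rangle=0$. On $I'$ choose a smooth covector $\theta(t)$ and a smooth vector $b(t)$ with
\[
\langle\theta,\dot x\rangle=0,\qquad\langle\theta,\xi\rangle=1,\qquad\langle\lambda,b\rangle=0,\qquad\langle\mu,b\rangle=1 .
\]
Take $\kappa\in C_c^\infty(I')$ with $\int\kappa=1$, and apply \eqref{eq:pert} with $V=s\kappa(t)\langle\theta(t),w\rangle b(t)$, $s\in\R$. The frame is unchanged along $x$, and $L$ becomes $L+s\kappa\,b\otimes\theta$. As $\langle\lambda,b\rangle=0$, the curve $(x,\lambda)$ is still a normal extremal.

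Let $\Lambda_s$ be the differential at $u$ of the new endpoint map. Differentiating \eqref{eq:lin} in $s$, we get
\[
\Big\langle\mu(T),\frac{d}{ds}\Big|_{s=0}\Lambda_sv\Big\rangle=\int\kappa\langle\mu,b\rangle\langle\theta,\xi\rangle\,dt=1 .
\]
Since $\Lambda_0v=0$, the vector $s^{-1}\Lambda_sv$ converges, as $s\to0$, to a vector outside the image of $\Lambda_0$. Hence $\rank\Lambda_s>\rank\Lambda_0$ for all small $s\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:perturb}}
Call \emph{selected} the finitely many minimizers given by Definition~\ref{d:balanced}. The function $\Phi_\alpha$ equals $T/2$ on all minimizers to $p$. So, by (b), each selected control is isolated in the compact set of minimizers from $q$ to $\Pi$. The remaining minimizers thus form a compact set too. By (c), the midpoints of the selected curves have disjoint compact neighborhoods in $B(q,T)\setminus\{q\}$, each of which meets only one minimizer to $\Pi$. Let $K$ be their union.

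Fix $p\in\Pi$. Since $N>n$, there are covectors $\omega_1,\dots,\omega_N$ that span $T_p^*\R^n$ and have zero sum. The covectors $\lambda_\alpha+\eps\omega_\alpha$ have zero sum. They span for all small $\eps\neq0$, because one of their $n\times n$ minors is a non-zero polynomial in $\eps$. Rescaling them by positive factors, we obtain $\lambda^\nu_\alpha\to\lambda_\alpha$ with $H(\lambda_\alpha^\nu)=\frac12$ and
\begin{equation}\label{eq:span}
\min_\alpha\langle\lambda_\alpha^\nu,\xi\rangle\le-c_\nu|\xi|\qquad\forall\,\xi\in\R^n,
\end{equation}
for some $c_\nu>0$. Do this for each $p\in\Pi$, and apply Lemma~\ref{l:connect} to each selected curve. For large $\nu$, each new curve avoids the perturbations made for the others. We obtain frames $X^\nu\to X$, equal to $X$ outside $K$. For each $p$ they have non-singular unit speed controls $u_\alpha^\nu\to u_\alpha$, with endpoint $p$ and with a normal lift ending at $\lambda_\alpha^\nu$.

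\emph{The distance of $p$.} We claim that $\dd^\nu(q,p)=T$ for large $\nu$. Otherwise, along a subsequence, there are controls $v^\nu$ with $\End^\nu(v^\nu)=p$ and $\|v^\nu\|^2<T$, converging weakly to some $v$. By (E2), $\End(v)=p$, so $\|v\|^2\ge T$. Hence the convergence is strong, and $\gamma_v$ is a minimizer.

If $\gamma_v$ is not selected, it avoids $K$, and so does the trajectory of $v^\nu$ for large $\nu$. The latter is then a trajectory of $X$ from $q$ to $p$ of length less than $T$, which is impossible.

Suppose that $v=u_\alpha$. Define $\Phi^\nu_\alpha$ by \eqref{eq:Phi}, using $\End^\nu$ and $\lambda_\alpha^\nu$. By (b) and (E2), for large $\nu$ it is convex on a ball centered at $u_\alpha$ that does not depend on $\nu$. This ball eventually contains $v^\nu$ and the critical point $u_\alpha^\nu$. So
\[
\tfrac12\|v^\nu\|^2=\Phi_\alpha^\nu(v^\nu)\geq\Phi^\nu_\alpha(u_\alpha^\nu)=\tfrac12T,
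\]
again a contradiction. The claim is proved.

\emph{The distance near $p$.} Fix a large $\nu$. Since $\End^\nu$ is a submersion at $u_\alpha^\nu$, there is a smooth map $\sigma_\alpha$, defined near $0\in\R^n$, with $\sigma_\alpha(0)=u_\alpha^\nu$ and $\End^\nu(\sigma_\alpha(\xi))=p+\xi$. By \eqref{eq:dual},
\[
\dd^\nu(q,p+\xi)^2\le T\|\sigma_\alpha(\xi)\|^2=T^2+2T\langle\lambda_\alpha^\nu,\xi\rangle+O(|\xi|^2).
\]
Taking the minimum over $\alpha$ and using \eqref{eq:span}, we get $\dd^\nu(q,p+\xi)<T$ for all small $\xi\neq0$. \hfill$\qed$

\section{Proof of the results}\label{s:proofs}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:generic}}
Let $\mathcal U_m\subset\mathcal F$ be the set of frames with the following property. There are $r>0$ and disjoint closed Euclidean balls $D_1,\dots,D_m\subset\R^n\setminus\{0\}$, with centers $p_1,\dots,p_m$, such that
\begin{equation}\label{eq:cavity}
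\max_{\partial D_\ell}\dd(0,\cdot)<r<\dd(0,p_\ell),\qquad\max_{D_\ell}\dd(0,\cdot)<\frac1m,\qquad\ell=1,\dots,m.
\end{equation}
By (E3), $\mathcal U_m$ is open. We show that it is dense.

Let $T=2\pi$. Theorems~\ref{t:exist} and~\ref{t:perturb}, with a diagonal argument, give frames $X^\nu\to\hat X$, each equal to $\hat X$ near $0$, such that $\dd^\nu(0,\cdot)$ has $m$ strict local maxima with value $T$. Choose a compact set $K$ that contains, for all large $\nu$, the support of $X^\nu-\hat X$ and the ball $\bar B^\nu(0,2T)$.

A function that vanishes to infinite order at $0$ is a $C^\infty$ limit of functions that vanish near $0$. So it is enough to approximate a frame $X\in\mathcal F$ that equals $\hat X$ on a neighborhood $O$ of $0$, which we take inside the unit ball. Fix $\rho>0$ with $\delta_\rho K\subset O$ and $2\rho T<1/m$, and set
\[
Z^\nu:=X+\rho^{-1}(\delta_\rho)_*(X^\nu-\hat X).
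\]
Then $Z^\nu\to X$, and $Z^\nu\in\mathcal F$ for large $\nu$. On $O$ we have $Z^\nu=\rho^{-1}(\delta_\rho)_*X^\nu$. Hence, on the ball of radius $2\rho T$, the distance from $0$ for $Z^\nu$ is $\rho\,\dd^\nu(0,\delta_\rho^{-1}(\cdot))$. It has $m$ strict local maxima with value $\rho T$. Small balls around them, and a radius $r$ slightly less than $\rho T$, satisfy \eqref{eq:cavity}. This proves the density.

By Baire's theorem, $\bigcap_m\mathcal U_m$ is residual and non-empty. Take a frame in this set. For each $m$, the inequalities \eqref{eq:cavity} hold for all $r$ in an open interval $I_m\subset(0,1/m)$. The maximum of $\dd(0,\cdot)$ over $D_1$ is attained at an interior point, at distance less than $1/m$ from $0$. This proves (i).

For $r\in I_m$, the sphere $S(0,r)$ avoids each $\partial D_\ell$ and meets the interior of each $D_\ell$. It also meets the complement of $\bigcup_\ell D_\ell$, which is connected, contains $0$, and is unbounded for $\dd$. So it has more than $m$ components. Finally,
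\[
\partial D_1\cup\dots\cup\partial D_m\subset B(0,r)\subset\bar B(0,r)\subset\R^n\setminus\{p_1,\dots,p_m\}.
\]
The classes of the spheres $\partial D_\ell$ are independent in the homology of the last space, hence in that of both balls. This proves (ii). \hfill$\qed$

\subsection{Proof of Proposition~\ref{p:step2}}
In step at most $2$, the function $\ff=\frac12\dd(q,\cdot)^2$ is locally Lipschitz in charts on all of $M$, including at $q$ (see \cite[Section 6]{AL} and \cite{BR}). Take a local orthonormal frame, and coordinates $(x,w)\in\R^k\times\R^{n-k}$ centered at $q$ with $X_j(0)=\partial_{x_j}$. Let $E=x\cdot\partial_x+2w\cdot\partial_w$.

Along a horizontal curve of small length $r$ issuing from $q$ we have $|x|=O(r)$ and $|w|=O(r^2)$. Expand $X_j=\partial_{x_j}+\ell_j(x)\cdot\partial_w+R_j$, with $\ell_j$ linear. The $x$-components of $R_j$ are $O(|x|+|w|)$, and its $w$-components are $O(|x|^2+|w|)$. It follows that, along the curve, the field $[X_j,E]-X_j=[R_j,E]-R_j$ has $x$-components $O(r)$ and $w$-components $O(r^2)$.

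Let $p$ be a point of differentiability of $\ff$, at small distance $r>0$ from $q$. Let $u$ be the control of a minimizer to $p$, parametrized on $[0,1]$ with $|u|=r$. Then $u$ minimizes $\frac12\|\cdot\|^2-\ff\circ\End$, so it has a normal lift with $\lambda(1)=d_p\ff$. By the Lipschitz bound and the adjoint equation, $\lambda(t)$ is bounded uniformly in $p$. Its $x$-components are $O(r)$, since $\langle\lambda,X_j\rangle=u_j$. Therefore
\[
E\ff(p)=\int_0^1\frac{d}{dt}\langle\lambda,E\rangle\,dt=\int_0^1\sum_ju_j\langle\lambda,[X_j,E]\rangle\,dt=r^2+O(r^3).
\]
So $E\ff\geq\ff$ almost everywhere in a neighborhood of a closed Euclidean ball $D$ centered at $q$. By Fubini's theorem and continuity, $\ff$ is strictly increasing along \emph{every} curve $s\mapsto(sx,s^2w)$, with $s\in[0,1]$ and $(x,w)\in\partial D$.

For small $r$ the ball $\bar B(q,r)$ lies in the interior of $D$. Each of these curves then meets $S(q,r)$ exactly once, at a parameter that depends continuously on $(x,w)$. Rescaling $s$ by this parameter gives the required homeomorphism with $(D,\partial D)$. \hfill$\qed$

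\section{Sub-Riemannian geometry of the free step-two group}\label{s:free}

From now on $T=2\pi$. Let $\F=U\oplus\Lambda^2U$ be the free Carnot group of step $2$ on $U=\R^4$, with left-invariant orthonormal frame $X_1,\dots,X_4$. A control $u\in L^2([0,T],U)$ defines the curve $\gamma_u=(x,w)$ issuing from $0$, where
\[
\dot x=u,\qquad\dot w=\tfrac12\,x\wedge u .
\]
We denote by $f$ the distance from $0$ in $\F$.

\subsection{A family of minimizers}
Identify $U$ with $\mathbb C^2$, with real basis $e_1$, $e_2=ie_1$, $e_3$, $e_4=ie_3$. Consider the periodic unit control
\[
\bar u(t)=\Big(\sqrt{\tfrac23}\,e^{it},\ \sqrt{\tfrac13}\,e^{2it}\Big),\qquad\text{which solves}\quad\dot{\bar u}=J\bar u,\quad J=\mathrm{diag}(i,2i).
\]

\begin{lemma}\label{l:brockett}
For every $s\in\R$, the control $\bar u(\cdot+s)$ defines a minimizer from $0$ to the point $(0,w_*)$, where $w_*=\frac{2\pi}{3}e_1\wedge e_2+\frac{\pi}{6}e_3\wedge e_4$. This minimizer has no singular subarc.
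\end{lemma}
\begin{proof}
A control with $x(T)=0$ has an expansion $u=\sum_{l\geq1}(a_l\cos lt+b_l\sin lt)$. Then
\[
w(T)=\sum_{l\ge1}w_l,\qquad w_l:=\frac\pi l\,a_l\wedge b_l,\qquad\|u\|^2=\pi\sum_{l\ge1}(|a_l|^2+|b_l|^2)\geq2\sum_{l\ge1}l\,|w_l|_* .
\]
Here $|\cdot|_*$ is half the trace norm of a skew-symmetric matrix, which is the usual norm on simple $2$-vectors. These formulas show that $\bar u(\cdot+s)$ ends at $(0,w_*)$.

Take any control ending at $(0,w_*)$. We have $|w_*|_*=5\pi/6$. Also $|w_*-w_1|_*\geq\pi/6$: indeed $w_1$ has a non-trivial kernel, the least singular value of $w_*$ is $\pi/6$, and $|\cdot|_*$ dominates the operator norm. Hence
\[
\tfrac12\|u\|^2\geq\sum_{l\geq1}|w_l|_*+\sum_{l\geq2}|w_l|_*\geq|w_*|_*+|w_*-w_1|_*\geq\pi=\tfrac12\|\bar u\|^2 .
\]

Finally, let $\mu$ be an abnormal lift of a subarc of one of these minimizers, with control $u$. The functions $h_{jl}=\langle\mu,[X_j,X_l]\rangle$ are constant. Differentiating $\langle\mu,X_l\rangle=0$ gives $\sum_ju_jh_{jl}=0$. The values of $\bar u$ on any interval span $U$, so $h_{jl}=0$. Thus $\mu=0$, a contradiction.
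\end{proof}

The group $\mathrm O(4)$ acts on $\F$ by isometric automorphisms, and the orbit of $w_*$ is infinite. Given $m$, choose $R_1,\dots,R_m\in\mathrm O(4)$ such that the points $p_\ell=(0,R_\ell w_*)$ are distinct. Let $\Pi=\{p_1,\dots,p_m\}$, and let $\Gamma$ be the family of minimizers with controls
\[
u_{\ell,\alpha}(t)=R_\ell\,\bar u\Big(t+\frac{2\pi\alpha}{252}\Big),\qquad\ell=1,\dots,m,\quad\alpha\in\Z/252 .
\]
We call $\alpha$ the \emph{label} of the curve. Each point of $\Pi$ is the endpoint of exactly one curve with each label. By Lemma~\ref{l:interior}, the curves of $\Gamma$ meet only at their ends, and $f$ is smooth near their interior points.

A \emph{triple} consists of three curves with the same endpoint and with labels $\alpha$, $\alpha+84$, $\alpha+168$. Their controls differ by time shifts of $2\pi/3$, so they have zero sum.

\subsection{Calibration of triples}

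\begin{lemma}\label{l:calib}
For each $\gamma\in\Gamma$ there is a smooth one-form $\tau_\gamma$, defined on a neighborhood of $\gamma((0,T])$ in $\F$, such that:
\begin{itemize}
\item[(i)] $\sum_j\tau_\gamma(X_j)^2\le1$, and $\tau_\gamma(\dot\gamma)=1$;
\item[(ii)] $\tau_\gamma=df$ near $\gamma((0,T/2])$;
\item[(iii)] the three forms of a triple have zero sum near the common endpoint.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find forms satisfying (i) and (iii) near the endpoint of a triple. Indeed $df$ satisfies (i) near $\gamma((0,T))$, and (i) is preserved by convex combinations, so one can pass from one form to the other by a cut-off.

By symmetry we may assume $R_\ell=\mathrm{Id}$. Let $u_0,u_1,u_2$ be the three periodic controls, and set
\[
a_j=u_j(0),\qquad c_j(s)=\int_0^su_j(t)\,dt .
\]
At time $T+s$, the $j$-th curve projects to $c_j(s)\in U$. The unit vectors $a_j$ have zero sum, so they form angles of $120$ degrees in a plane $P$. We construct a smooth map $g$, from a neighborhood of $0\in U$ to $\mathrm{SO}(U)$, such that for small $s$
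\begin{equation}\label{eq:g}
g(c_j(s))\,a_j=u_j(s),\qquad j=0,1,2 .
\end{equation}
The forms $\langle g(x)a_j,dx\rangle$, pulled back to $\F$, then satisfy (i) and (iii).

\emph{First order.} We have $JP\perp P$, because $J$ is skew-symmetric and
\[
\langle Ja_0,a_1\rangle=\tfrac23\sin\tfrac{2\pi}3+2\cdot\tfrac13\sin\tfrac{4\pi}{3}=0 .
\]
Let $\varsigma_j$ be the reflection of $P$ that fixes $a_j$, extended by zero on $P^\perp$. Then $\varsigma_0+\varsigma_1+\varsigma_2=0$. The operators $\Omega_j=J\varsigma_j+\varsigma_jJ$ are skew-symmetric, have zero sum, and satisfy $\Omega_ja_j=Ja_j$. So there is a linear map $\Omega:U\to\mathfrak{so}(U)$ with $\Omega(a_j)=\Omega_j$, and
\[
e^{-\Omega(c_j(s))}u_j(s)=a_j+s(Ja_j-\Omega_ja_j)+O(s^2)=a_j+O(s^2).
\]
The map $S\mapsto e^Sa_j$, from $\mathfrak{so}(U)$ to the unit sphere, is a submersion at $0$. Hence the left-hand side equals $e^{s^2S_j(s)}a_j$, for some smooth curve $S_j$ in $\mathfrak{so}(U)$.

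\emph{Higher order.} Let $t_j(x)$ be the smooth function of $\langle x,a_j\rangle$, defined near $0$, such that $t_j(c_j(s))=s$. Let $n_j\in P$ be a unit vector orthogonal to $a_j$, and set
\[
\psi_j(x)=\prod_{l\neq j}\big\langle x-c_l(t_l(x)),n_l\big\rangle .
\]
This function vanishes on $c_l$ for $l\neq j$. Moreover $\psi_j(c_j(s))=s^2\kappa_j(s)$, with $\kappa_j$ smooth and $\kappa_j(0)=\prod_{l\neq j}\langle a_j,n_l\rangle\neq0$. Thus \eqref{eq:g} holds for
\[
g(x)=e^{\Omega(x)}\exp\Big(\sum_{j}\frac{\psi_j(x)}{\kappa_j(t_j(x))}\,S_j(t_j(x))\Big).\qedhere
\]
\end{proof}

\section{Construction of balanced points}\label{s:constr}

\subsection{The magnetic potential}
Since $\dim V_3=168=252-84$, we can fix a linear identification
\begin{equation}\label{eq:V3}
V_3=\big\{z\in\R^{\Z/252}\ \big|\ z_\alpha+z_{\alpha+84}+z_{\alpha+168}=0\ \text{ for all }\alpha\big\}.
\end{equation}
Fix also a smooth function $\chi:\R\to\R$, equal to $0$ near $0$ and to $1$ on $[T/4,+\infty)$. For $\gamma\in\Gamma$, define a one-form $\beta_\gamma$ near the embedded arc $\gamma([0,T])$ by
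\begin{equation}\label{eq:beta}
\beta_\gamma=\begin{cases}d\big(\chi(f)(f-T)\big)&\text{near }\gamma([0,T/2]),\\ \tau_\gamma&\text{near }\gamma([T/2,T]).\end{cases}
\end{equation}
Both expressions equal $df$ near $\gamma(T/2)$. The form $\beta_\gamma$ is smooth, vanishes near $0$, and satisfies $\int_\gamma\beta_\gamma=-T/2+T/2=0$.

\begin{lemma}\label{l:A}
There is a smooth $V_3$-valued one-form $A=(A_\alpha)$, with compact support in $\F\setminus\{0\}$, such that for every $\gamma\in\Gamma$:
\begin{itemize}
\item[(i)] $A_\alpha=\beta_\gamma$ near $\gamma([0,T])$, where $\alpha$ is the label of $\gamma$;
\item[(ii)] $\int_\gamma A=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Curves with the same label meet only at $0$. So for each $\alpha$ there is a real one-form $B_\alpha$, with compact support in $\F\setminus\{0\}$, that satisfies (i). By Lemma~\ref{l:calib}(iii), the form
\[
\Sigma_\alpha=B_\alpha+B_{\alpha+84}+B_{\alpha+168}
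\]
has compact support in $\F':=\F\setminus(\{0\}\cup\Pi)$. The traces on $\F'$ of the curves of $\Gamma$ are closed and disjoint. Hence there are smooth functions $\varphi_\alpha$ on $\F'$, with $\varphi_\alpha+\varphi_{\alpha+84}+\varphi_{\alpha+168}=1$, such that $\varphi_\alpha$ vanishes near the curves with label $\alpha$. The forms $A'_\alpha=B_\alpha-\varphi_\alpha\Sigma_\alpha$ are the components of a $V_3$-valued form $A'$ that satisfies (i).

For each $\gamma\in\Gamma$, choose a real one-form $\theta_\gamma$ with $\int_\gamma\theta_\gamma=1$, supported near $\gamma(T/2)$ and away from the other curves. Then
\[
A=A'-\sum_{\gamma\in\Gamma}\Big(\int_\gamma A'\Big)\theta_\gamma
\]
satisfies (ii). If $\gamma$ has label $\alpha$, then $\int_\gamma A'_\alpha=\int_\gamma\beta_\gamma=0$, so (i) still holds.
\end{proof}

\subsection{The second variation}

\begin{lemma}\label{l:second}
Let $\gamma\in\Gamma$ have label $\alpha$ and control $u_*$. The function
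\[
\Psi(u)=\tfrac12\|u\|^2-\int_{\gamma_u}A_\alpha,\qquad u\in L^2([0,T],U),
\]
has a local minimum at $u_*$. Its Hessian $Q\geq0$ at $u_*$ satisfies $Q(v)>0$ for every $v\neq0$ in the kernel of the differential at $u_*$ of the endpoint map of $\F$.
\end{lemma}
\begin{proof}
Let $h=(\tau_\gamma(X_j))_{j=1}^4$. By Lemma~\ref{l:calib}(i), $|h|\le1$ and $h(\gamma(t))=u_*(t)$. Fix $t_0\in(0,T/2)$. If $u$ is close enough to $u_*$, then \eqref{eq:beta} and Lemma~\ref{l:calib}(ii) give
\[
\int_{\gamma_u}A_\alpha=f(\gamma_u(t_0))-T+\int_{t_0}^T\langle h(\gamma_u),u\rangle\,dt .
\]
We also have
\[
f(\gamma_u(t_0))\le\int_0^{t_0}|u|\,dt\le\frac12\int_0^{t_0}(|u|^2+1)\,dt,\qquad\langle h,u\rangle\le\frac12(|u|^2+1)-\frac12|u-h|^2 .
\]
Since $\Psi(u_*)=T/2$, these three relations yield
\[
\Psi(u)-\Psi(u_*)\geq\frac12\int_{t_0}^T|u-h(\gamma_u)|^2\,dt .
\]
So $u_*$ is a local minimum. Expanding to second order, with $\xi$ as in \eqref{eq:lin}, we get
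\[
Q(v)\geq\int_{t_0}^T|v-Dh(\gamma)\xi|^2\,dt\qquad\forall\,t_0\in(0,T/2).
\]
If $Q(v)=0$, then $v=Dh(\gamma)\xi$ almost everywhere, and \eqref{eq:lin} becomes a homogeneous linear equation for $\xi$ on $(0,T]$. If also $\xi(T)=0$, then $\xi=0$ and $v=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:exist}}
The subgroup of $\G$ generated by $U$ is $\F$, so we can regard $\Pi$ as a subset of $\G$. Sending $Y$ to zero defines a homomorphism $\G\to\F$. We use it to pull back $A$ to $\G$.

Write controls on $\G$ as pairs $(u,y)$, with values in $U\oplus Y$. Let $\End^0$ be the endpoint map of $\hat X$ from $0$, and let $z:\G\to V_3$ be the last exponential coordinate. Sending $U$ to zero defines a homomorphism onto the free group of step $3$ on $Y$, and this homomorphism preserves $z$. Therefore
\begin{equation}\label{eq:cubic}
z(\End^0(u,y))=C(y),
\end{equation}
where $C$ is a continuous homogeneous polynomial of degree three in $y\in L^2([0,T],Y)$.

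We identify elements of the central subspace $V_3$ with invariant vector fields. Choose $\phi\in C^\infty_c(\G)$ equal to $1$ on the Carnot ball $B(0,3T)$. For $\eta>0$ set
\[
X_j^\eta:=\hat X_j+\eta\,\phi\,A(\hat X_j),\qquad j=1,\dots,12 .
\]
These frames equal $\hat X$ outside a fixed compact subset of $\G\setminus\{0\}$, and they converge to $\hat X$ as $\eta\to0$. The form $A$ is invariant under translations by $V_3$. So, for all small $\eta$ and all controls of length at most $2T$, the trajectories stay in $\{\phi=1\}$ and
\begin{equation}\label{eq:Endeta}
\End^\eta(u,y)=\End^0(u,y)\cdot\exp\Big(\eta\int_{\gamma_u}A\Big),
\end{equation}
where $\gamma_u$ is the curve in $\F$ with control $u$. Fix such an $\eta$. We show that $\Pi$ is balanced for $X^\eta$.

\emph{Minimizers.} The $X^\eta$-trajectory of any control $(u,y)$ projects to $\gamma_u$ in $\F$. If it ends at $p_\ell$, its length is at least $T$ by Lemma~\ref{l:brockett}. Equality forces $y=0$, and forces $\gamma_u$ to be a minimizer. On the other hand, by \eqref{eq:Endeta} and Lemma~\ref{l:A}(ii), the controls $(u_{\ell,\alpha},0)$ end at $p_\ell$. Thus $\Pi\subset S(0,T)$, and these controls give $N=252>246$ distinct minimizers to each $p_\ell$. Condition (c) of Definition~\ref{d:balanced} follows from Lemma~\ref{l:interior}, applied to the projections in $\F$.

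\emph{Covectors.} At $p_\ell$ take
\[
\lambda_\alpha:=\eta^{-1}dz_\alpha,\qquad\alpha\in\Z/252 .
\]
Condition (a) holds by \eqref{eq:V3}. Since $z(p_\ell)=0$, formulas \eqref{eq:cubic} and \eqref{eq:Endeta} give, near $(u_{\ell,\alpha},0)$,
\[
\Phi_\alpha(u,y)=\Psi(u)+\tfrac12\|y\|^2-\eta^{-1}C_\alpha(y)+|\End^\eta(u,y)-p_\ell|^2,
\]
with $\Psi$ as in Lemma~\ref{l:second}. The first and second differentials of $C_\alpha$ vanish at $y=0$. Hence $(u_{\ell,\alpha},0)$ is a critical point of $\Phi_\alpha$, with Hessian
\[
(v,y)\mapsto Q(v)+\|y\|^2+2\,|d\End^\eta(v,y)|^2 .
\]
All three terms are non-negative. If they all vanish, then $y=0$, and $v$ lies in the kernel of the differential of the endpoint map of $\F$. Lemma~\ref{l:second} then gives $v=0$. So the Hessian is positive definite. By (E1) it is a compact perturbation of the identity, hence it is coercive. This is condition (b). \hfill$\qed$

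\begin{rmk}
The step enters only through the degree of $C$. If $z$ belonged to the second layer, $C$ would be quadratic, and the term $\eta^{-1}C_\alpha$ would destroy the positivity of the Hessian for small $\eta$. This agrees with Proposition~\ref{p:step2}.
\end{rmk}

\end{document}
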